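# An entire special Lagrangian graph of bounded slope in dimension five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a real analytic, non-quadratic solution of the special Lagrangian equation on all of $\mathbb R^5$ with bounded Hessian. Hence the Bernstein theorem for special Lagrangian graphs of bounded slope holds exactly in dimensions $n\le4$. The proof is not computer-assisted.

## 1. Introduction

The graph of $\nabla u$ in $\mathbb C^n$ is special Lagrangian, and so minimizes volume [HaL], when the eigenvalues of $D^2u$ satisfy
$$\sum_{i=1}^n\arctan\lambda_i=\Theta \tag{1}$$
for a constant $\Theta$. Must a smooth entire solution with bounded Hessian be a quadratic polynomial?

**Known results.** The question goes back to Jost–Xin [JX] and Yuan [Y1]. The answer is yes for $n\le3$ by Fischer-Colbrie [FC], and for $n=4$ by Nadirashvili–Vlăduţ [NV]. In these dimensions a lower Hessian bound suffices ([Y1]; see [M, §4]). In all dimensions the answer is yes for convex solutions [JX, Y1] and for $|\Theta|>(n-2)\pi/2$ [Y2]. The known non-quadratic entire solutions, such as those of [L], have unbounded Hessian. The arXiv version of [JX] asserts a positive answer for all $n$, but the later literature treats $n\ge5$ as open [M], and our theorem disproves that assertion.

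The closest result is due to Bhattacharya, Orriols and Skorobogatova [BOS]. By computer-assisted shooting they found a *singular* 2-homogeneous solution in $C^{1,1}(\mathbb R^5)\setminus C^2$. This does not settle the Bernstein question, because no general theorem smooths such a cone to a graph. Indeed, viscosity solutions of (1) need not even be $C^1$ [MS].

**Theorem.** There is a real analytic odd function $u:\mathbb R^5\to\mathbb R$ with
$$\sum_{i=1}^5\arctan\lambda_i(D^2u)=0,\qquad |\lambda_i(D^2u)|\le300,\qquad D^2u(0)=0,$$
such that $R^{-2}u(Rx)$ converges as $R\to\infty$, smoothly away from $0$, to a nonzero 2-homogeneous solution. In particular, $u$ is not quadratic.

Adding dummy variables, and considering the functions $R^{-2}u(Rx)$, gives the following.

**Corollary.** Smooth entire solutions of (1) with bounded Hessian are all quadratic if and only if $n\le4$. The same holds for semiconvex solutions. For $n\ge5$, the Hessians of smooth solutions have no interior modulus of continuity depending only on the $C^{1,1}$ norm.

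**Method.** We use the idea of Pacini [P]: locate isotropic orbits by the moment map, and study them through the orbit volume, whose logarithmic gradient is minus their mean curvature (see also [HsL]). Our group is $SO(3)$, as in [NTV, BOS]. The relevant orbits lie in the zero level of the moment map and have volume $|W|$ for a holomorphic cubic $W$. The function $\log|W|$ drives several maximum principles, which together keep the tangent planes away from the vertical (§4). A continuity argument in the boundary data, with a one-sided blow-up in the spirit of Hardt–Simon [HS], then produces the solution (§§5–6). The existence of a singular cone is reproved along the way.

Angles without a degree sign are in radians, and $\|\cdot\|$ is the operator norm.

## 2. Reduction to $\mathbb C^2$

From now on $n=5$ and $\Theta=0$. Identify $\mathbb R^5$ with the traceless symmetric $3\times3$ matrices, on which $SO(3)$ acts by conjugation. Identify the diagonal matrices isometrically with $\mathbb R^2$ so that $\det$ is a positive multiple of $\operatorname{Re}(x_1+ix_2)^3$. Let $(r,\vartheta)$ be polar coordinates, and put
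$$\Omega=\{\det>0\},\qquad\Omega^*=\overline\Omega\setminus\{0\},\qquad S=\{r>0,\ 0\le\vartheta\le\pi/6\}.$$
Every orbit in $\Omega^*$ meets $S$ once. The *wall* $\{\vartheta=0\}$ lies inside $\Omega$, and the *edge* $\{\vartheta=\pi/6\}$ lies on $\partial\Omega$. Smooth invariant functions on $\Omega^*$ correspond to functions on $S$ whose even extension across the wall is smooth. We call $u^R(x)=R^{-2}u(Rx)$ a *dilate* of $u$.

The gradient graph of an invariant function $u$ is the union of the orbits through the surface $\Sigma=\{z=x+i\nabla u(x)\}\subset\mathbb C^2$. The three coordinate rotations move $z$ in orthogonal directions, with speeds proportional to $|z_2|$ and $|\sqrt3z_1\pm z_2|$. So the orbit volume is proportional to $|W|$, where
$$W=z_2(\sqrt3z_1+z_2)(\sqrt3z_1-z_2).$$
Take the arguments of the three factors in $(-\pi/2,\pi/2)$, and let $\Phi$ be their sum. Their tangents are the eigenvalues of $D^2u$ in the three orbit directions. If $\theta$ is the sum of the arctangents of the two eigenvalues along $\mathbb R^2$, then (1) reads
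$$\theta=-\Phi.$$

On invariant functions the Laplacian of the graph is $L=\Delta_\Sigma+\nabla\log|W|\cdot\nabla$. Put $v=x\cdot\nabla u-2u$, so that $dv=\operatorname{Im}(\bar z\cdot dz)$. For a solution, $\Sigma$ is stationary for the area weighted by $|W|$. Therefore
$$Lz_i=\overline{\partial_i\log W},\qquad L\big(\tfrac12|z|^2+iv\big)=5. \tag{2}$$

We use the following scale-invariant quantities:
$$\varphi=\arg z_1,\quad\psi=\arg z_2,\quad\beta=\varphi-\psi,\quad s=z_2/z_1=\sqrt T e^{-i\beta},$$
$$\omega=\arg(3-s^2),\quad E=3\varphi+2\psi,\quad\chi=-\Phi-\varphi-\psi.$$
On the wall, $s=0$ and $\psi=\arctan u_{22}$. For $T<3$,
$$\Phi=2\varphi+\psi+\omega,\qquad\chi=-E-\omega,\qquad5\Phi=\beta+3E+5\omega. \tag{3}$$

The vector field $X=e^{-i\Phi}(-\bar z_2,\bar z_1)$ satisfies $X\log z_1=-\sqrt Te^{i\chi}$ and $X\log z_2=e^{i\chi}/\sqrt T$. Where $\cos\chi>0$ it increases $T$. Write $'$ for $d/dT$ along $X$, and put $g=\tan\chi/(2T)$. Then
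$$\varphi'=-\frac{Tg}{1+T},\qquad\psi'=\frac g{1+T},\qquad\beta'=-g,\qquad E'=g\,\frac{2-3T}{1+T}, \tag{4}$$
$$\chi'=-\frac{3\sin2\beta}{|3-s^2|^2}-g\left[\frac{2-3T}{1+T}+\frac{2(T^2-3T\cos2\beta)}{|3-s^2|^2}\right]. \tag{5}$$

Let $\tau=(\sqrt3/2,1/2)$ and $\nu=(1/2,-\sqrt3/2)$ be the tangent and inner normal of the edge. In these coordinates $W=z_\tau^3-3z_\tau z_\nu^2$. If $u=\varepsilon r^2$ on the edge, we write there, in the basis $(\tau,\nu)$,
$$\nabla u=r(a,q),\qquad D^2u=\begin{pmatrix}a&b\\b&c\end{pmatrix},\qquad a=2\varepsilon .$$
With $m=q/\sqrt3$ we then have
$$\tan\varphi=a+m,\qquad\tan\psi=a-3m,\qquad r\,\partial_rq=b-q=v_\nu/r. \tag{6}$$
For $m\ge0$ put $\mu_1=\arctan m$ and $\mu_3=\arctan3m$. Then
$$0\le\mu_3-\mu_1\le30^\circ,\quad\mu_3-2\mu_1<9^\circ,\quad2\mu_3-\mu_1<98.9^\circ,\quad6\mu_3-9\mu_1<106^\circ, \tag{7}$$
since the four maxima occur at $m^2=\frac13,\frac1{15},\frac53,\frac17$ respectively.

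## 3. Two pointwise inequalities

Let $\mathcal D$ be the compact convex set
$$\mathcal D=\{s=\sqrt Te^{-i\beta}:\ 0\le\beta\le135^\circ,\ T+\tfrac2{\sqrt3}\operatorname{Re}s\le1\}.$$
The last condition is equivalent to $\operatorname{Re}(z_\tau\bar z_\nu)\ge0$. The boundary consists of a *segment* ($\beta=0$), a *ray* ($\beta=135^\circ$) and an *arc*. The arc is parametrized by (6) with $a=0$, so on it $\beta=\mu_1+\mu_3$ and $\omega=\mu_3-2\mu_1$. On the ray, $\omega=-\arctan(T/3)$.

The functions $\beta$ and $\omega$ are bounded and harmonic in $s$. On $\mathcal D$ we have $T<9/4$, and
$$T\le1,\ \ 0\le\omega<9^\circ\quad\text{if }\beta\le90^\circ;\qquad 90^\circ-\beta\le\omega\le0\quad\text{if }\beta\ge90^\circ. \tag{8}$$

Define $\ell\in(27.4^\circ,27.5^\circ)$ by $\tan\ell=3\sqrt3/10$, and set
$$G=E-\max(-\omega,T/10),\qquad P(s)=1-2s^2-\tfrac8{3\sqrt3}s^3-\tfrac13s^4+\tfrac{3i}5(1+s^2)^2 .$$
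Expanding gives
$$8z_\tau^3z_\nu+3i\tan\ell\,(z_\tau^2+z_\nu^2)^2=\tfrac{3\sqrt3}2z_1^4P(s). \tag{9}$$

**Lemma 1.** Suppose that $s\in\mathcal D$, $0\le\beta\le135^\circ$, $G\le0$, $\varphi+\psi\ge-31^\circ$ and $2\varphi+\psi\ge-15^\circ$. Then

(a) $|\Phi|\le27^\circ$;

(b) $\operatorname{Im}\big(e^{i(4\varphi-3\Phi)}P(s)\big)>0$.

*Proof.* (a) By (3), $5\Phi\le\max(\beta+2\omega,\ \beta+5\omega+0.3T)$. The first entry is at most $135^\circ$ by (8). The second is subharmonic, and is at most $135^\circ$ on the segment and the ray. On the arc it equals $6\mu_3-9\mu_1+0.3T$. This is at most $106^\circ+18^\circ$ for $m^2\le1/3$, and at most $90^\circ+39^\circ$ for $m^2\ge1/3$. Hence $\Phi\le27^\circ$.

If $\beta\le90^\circ$, then $\Phi\ge2\varphi+\psi\ge-15^\circ$. Otherwise $\Phi=\beta/2+\frac32(\varphi+\psi)+\omega\ge43.5^\circ-\beta/2\ge-24^\circ$.

(b) We first determine $\arg P$ on $\partial\mathcal D$. On the segment, $\arg P\in(30^\circ,90^\circ]$. On the arc, (9) with $(z_\tau,z_\nu)=(1,iq)$ gives $\arg P=90^\circ-4\mu_1$. On the ray write $(1-0.7i)P=R+iI$. With $c_0=8/(3\sqrt6)$,
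$$R=1.42-2.6T-0.3c_0T^{3/2}-\tfrac{13}{150}T^2,\qquad I=-0.1-T\big(1.16-1.7c_0\sqrt T+\tfrac56T\big).$$
Since $1.85<1.7c_0<1.851$, the last bracket is positive. So $I<0$, and $\arg P=\arctan0.7+\arg(R+iI)$ with $\arg(R+iI)\in(-\pi,0)$. These three branches agree at the corners. By the argument principle $P$ has no zero in $\mathcal D$, so $\arg P$ is harmonic there.

We must show that $0<\Xi<180^\circ$, where
$$\Xi=4\varphi-3\Phi+\arg P=\tfrac\beta2-\tfrac52(\varphi+\psi)-3\omega+\arg P=\beta-E-3\omega+\arg P .$$

*Upper bound.* $\Xi$ is at most the harmonic function $\beta/2+77.5^\circ-3\omega+\arg P$. This is at most $167.5^\circ$ on the segment, and equals $167.5^\circ-\frac52(\mu_3-\mu_1)$ on the arc. Since $\arctan0.7<35^\circ$, on the ray it suffices to show
$$\delta+\arg(R+iI)\le0,\qquad\text{where }\delta=3\arctan(T/3).$$

If $R>0$, then $T<0.55$, so $|I|\le0.1+T(1.16-1.2\sqrt T)\le0.3$. Also $\tan\delta\le T/(1-T^2/3)$. Using $1.851T^{3/2}\le0.43T+2T^2$, we get
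$$(1-\tfrac{T^2}3)I+TR\le-0.1+0.26T+1.851T^{3/2}-\tfrac{10}3T^2\le-0.1+0.69T-\tfrac43T^2<0,$$
as required. If $R\le0$ and $T\le\sqrt3$, then $\delta\le90^\circ\le-\arg(R+iI)$. If $\sqrt3<T<9/4$, then $\delta<111^\circ$, $R<-3$ and $|I|<1$, which again suffices.

*Lower bound.* Since $G\le0$, $\Xi$ is at least the smaller of the harmonic functions
$$\beta-2\omega+\arg P,\qquad\beta-3\omega+\arg P-13^\circ .$$
Both are positive on the segment. On the arc the first equals $90^\circ-(\mu_3-\mu_1)\ge60^\circ$, so both are positive there. On the ray, either $R>0$ and $\arg P>-56^\circ$, or else $T>0.45$, $-\omega>8.5^\circ$ and $\arg P>-146^\circ$. Both functions are positive in either case. ∎

## 4. The a priori estimate

Let $M$ be the $2\times2$ Hessian of $u$ on $S$. Define $H$ and $J$ by
$$H=\frac{(1+\det M)\sin\ell+2u_{\tau\nu}\cos\ell}{\sqrt{\det(I+M^2)}},\qquad dv\wedge d|z|^2=J\,dx_1\wedge dx_2 .$$
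Since $J$ is odd in $x_2$, the function $J/x_2$ is smooth on $S$. Consider the inequalities
$$\varphi+\psi>-31^\circ,\qquad2\varphi+\psi>-15^\circ,\qquad\Phi<30^\circ,\qquad H>0\qquad\text{on }S. \tag{$\star$}$$

**Proposition 2.** Let $u$ be a smooth invariant solution on $\Omega^*$, with $u=\varepsilon r^2$ on $\partial\Omega$ and $\varepsilon\ge0$. Assume the non-strict form of $(\star)$, and one of the following:

(i) $u$ is 2-homogeneous and $s(S)\subset\mathcal D$;

(ii) $v\ge0$, $v\not\equiv0$, $J\ge0$ on $S$, and $u^R$ converges locally smoothly on $\Omega^*$, both as $R\to0$ and as $R\to\infty$, to solutions as in (i).

Then $(\star)$ holds, $s(S)\subset\mathcal D$, $G\le0$, $|\chi|\le55^\circ$ and $\|D^2u\|\le300$. In case (ii), $J/x_2>0$ on $S$.

*Proof.* We treat the cases together. The proof of (ii) uses the conclusion of (i) for the two limits.

**Step 1: preliminaries.** On the edge,
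$$b\ge q\ge0. \tag{10}$$
In case (i) this follows from (6) and $\beta\ge0$. In case (ii), $Lv=0$ and Hopf's lemma give $v_\nu>0$. So $b>q$, and $q$ increases from its nonnegative limit at $r=0$. Moreover $\partial_\tau|z|^2=2r(1+a^2+qb)>0$, so $J>0$ on the edge in case (ii).

Give $\Sigma$ the metric $|dz|^2/|z|^2$, with area form $\mathrm{vol}$ and Hodge star $*$. Put
$$Z=\kappa+i\alpha=\frac{\bar z\cdot dz}{|z|^2},\qquad\eta^1+i\eta^2=e^{i\Phi}\,\frac{z_1dz_2-z_2dz_1}{|z|^2}.$$
The forms $\kappa,\alpha,\eta^1,\eta^2$ are dual to the frame $z,iz,X,iX$. We have $\kappa=d\log|z|$ and $\alpha=dv/|z|^2$. The equation $\theta=-\Phi$ gives $\kappa\wedge\eta^1-\alpha\wedge\eta^2=\mathrm{vol}$. This is the equality case of Wirtinger's inequality, so
$$\eta^1=*\kappa,\qquad\eta^2=-*\alpha,\qquad|\kappa|^2+|\alpha|^2=1. \tag{11}$$

**Step 2: the Jacobian, in case (ii).** Put $w=|W||z|^2$. By (2),
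$$dZ=2i\,\alpha\wedge\kappa,\qquad\operatorname{div}(wZ)=5w. \tag{12}$$
The solution is analytic in $\Omega$. Near a zero of $J$, including any point of the wall, we can write
$$Z=e^{i\xi}(\cos j\;e^1-i\sin j\;e^2)$$
with analytic functions $\xi,j$, where $j$ is small, and an analytic oriented orthonormal coframe $e^1,e^2$. Then $\alpha\wedge\kappa=\cos j\sin j\,\mathrm{vol}$, so $j$ is a positive multiple of $J$.

In this step, subscripts on $\xi$, $j$ and $\log w$ denote frame derivatives, and $\equiv$ means equality up to an analytic multiple of $j$. Multiply (12) by $e^{-i\xi}$. The first equation and the imaginary part of the second give
$$de^1\equiv0,\qquad\xi_2\equiv-j_1,\qquad\xi_1\equiv j_2+j(\log w)_2-5\sin\xi . \tag{13}$$
Since $d(d\xi)=0$, the expression
$$j_{11}+j_{22}+\big(j(\log w)_2\big)_2$$
is a linear combination of $j,j_1,j_2$ with analytic coefficients.

By Step 1, $J\not\equiv0$. At a zero of $J$ in the interior of $S$, the leading Taylor term of $j$ would be a nonnegative homogeneous harmonic polynomial of positive degree. This is impossible.

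At a wall point take coordinates $(\rho,t)$, orthonormal at that point, with $t$ a positive multiple of $x_2$. Write $j=tk$, where $k\ge0$ is even in $t$. On $S$, $w$ is $t$ times a positive analytic function. So the leading Taylor term of $k$ satisfies $k_{\rho\rho}+k_{tt}+3k_t/t=0$, and is a harmonic polynomial on $\mathbb R\times\mathbb R^4$. Being nonnegative, it is constant. Thus $J/x_2>0$ on $S$.

On the wall take $e_1$ pointing outward. Then $\xi=\chi\in(-\pi,\pi)$, and (13) gives $\chi_1=2j_2-5\sin\chi\ge-5\sin\chi$. So $\chi$ has no negative minimum along the wall. Homogeneous solutions have $\chi=0$ on the wall, so $\chi\to0$ at both ends. Hence $\chi\ge0$ on the wall.

By (11), $\eta^1\wedge\eta^2=\alpha\wedge\kappa>0$, so $s$ is a local diffeomorphism in the interior of $S$. Its limit values as $r\to0,\infty$ lie in $\mathcal D$, and $s=0$ on the wall. On the edge, $\operatorname{Re}(z_\tau\bar z_\nu)=r^2aq\ge0$, and $\beta$ is monotone between its two limits by (6). So $s\in\mathcal D$ there too. Real linear functions of $s$ have no interior maxima and $\mathcal D$ is convex. Hence $s(S)\subset\mathcal D$.

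**Step 3: $G\le0$.** Off the wall, $\Sigma$ has a tangent field
$$\hat X=X+\lambda z-\mu\,iz,\qquad\lambda\in\mathbb R,\ \mu\ge0,$$
which points out of $S$ along the edge. In case (i), $\alpha=\eta^2=0$ and we take $\hat X=X$. In case (ii) we take a positive multiple of $-\nabla v$, which has this form by (11) and $J>0$.

On the wall, $G=-\chi\le0$. So if $G$ is positive somewhere, then $e^{-T}G$ attains a positive maximum off the wall. At that point $\chi<0$. By (3) and (8), also $\chi=(\beta+2\omega-5\Phi)/3\ge-50^\circ$.

Write $G=\min(G_1,G_2)$ with $G_1=-\chi$ and $G_2=E-T/10$. Note that $(3T-2)/(2T(1+T))\le0.34$ for all $T>0$.

- If $G=G_1$ at the point, then $\omega<0$, so $\beta>90^\circ$. By (5), $G_1'\le0.34\tan|\chi|<G_1$.
- If $G=G_2$, then $|\chi|=G_2+T/10+\omega\le G_2+0.26$. By (4),
$$G_2'\le0.34(\tan0.26+2.5G_2)-0.1<G_2 .$$

Moving along $z$ changes none of these quantities. Moving along $-iz$ fixes $T$ and decreases both $G_i$. Hence $e^{-T}G$ strictly increases in the direction $-\hat X$, a contradiction.

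So $G\le0$, and Lemma 1 applies on all of $S$. In particular $|\Phi|\le27^\circ$. Its proof also gives $\Phi\ge-24^\circ$, so $-50^\circ\le\chi\le55^\circ$.

**Step 4: the first two inequalities in $(\star)$.** Let $\Psi=k\varphi+\psi$ with $k=1$ or $2$, and suppose $\Psi$ attains its lower bound. By (6) and (7) this does not happen on the edge. Rescale so that $|z_1|=1$ at the point. In this step gradients refer to the Euclidean metric on $\Sigma$, and squares are complex bilinear. By (2),
$$L\Psi=-\frac{6(1-kT)\sin2\beta}{|z_1|^2|3-s^2|^2}-\operatorname{Im}\big[k(\nabla\log z_1)^2+(\nabla\log z_2)^2\big]. \tag{14}$$
We claim that at the minimum
$$\Lambda_k:=\frac{k(k+1)\sin2\chi}{1+k^2T}+\frac{6(1-kT)\sin2\beta}{|3-s^2|^2}\le0. \tag{15}$$

Off the wall, $d\Psi=0$ means that $(k/\bar z_1,1/\bar z_2)$ is tangent to the Lagrangian surface $\Sigma$. Since the Lagrangian angle is $-\Phi$, an orthonormal tangent basis is
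$$\frac{(k\sqrt Te^{i\varphi},\,e^{i\psi})}{\sqrt{1+k^2T}},\qquad e^{i\chi}\,\frac{(-e^{i\varphi},\,k\sqrt Te^{i\psi})}{\sqrt{1+k^2T}} .$$
Then (14) gives $L\Psi=-\Lambda_k$, which proves (15).

On the wall use Fermi coordinates $(\rho,t)$, with $\rho$ the arclength along the wall. Then $z_2=te^{i\psi(\rho,0)}+O(t^3)$, and $\partial_\rho\log z_1=e^{i\chi}$ at the point. The vectors $\partial_\rho z$ and $\partial_tz$ are Hermitian-orthogonal, so $\partial_t\log z_1=it\psi_\rho e^{i\chi}+O(t^3)$. At the minimum, $\psi_\rho=-k\sin\chi$. As $t\to0$ we get
$$\nabla\log|s|\cdot\nabla\varphi\to-(k+1)\sin\chi\cos\chi .$$
The last term of (14), with its sign, equals $2k\nabla\log|s|\cdot\nabla\varphi-2\nabla\log|z_2|\cdot\nabla\Psi$. In the limit, (14) therefore becomes $\Psi_{\rho\rho}+4\Psi_{tt}=-\Lambda_k$. This proves (15) on the wall.

For $k=1$ and $\Psi=-31^\circ$ we have $2\chi=155^\circ-\beta-2\omega$. Hence $\frac12(1+T)|3-s^2|^2\Lambda_1$ equals
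$$9\sin(\beta+25^\circ)+6T\sin(\beta-25^\circ)+T^2\sin(25^\circ-3\beta)+3(1-T^2)\sin2\beta .$$
For $\beta\le90^\circ$ this is at least $3\sin25^\circ-1>0$. For $\beta\ge90^\circ$ it is at least $(9\sin20^\circ-3)+(5T-T^2)>0$.

For $k=2$ and $\Psi=-15^\circ$, the bound $\varphi+\psi\ge-31^\circ$ gives $\beta\le63^\circ$, and so $T\le2/3$. Also $\chi=25^\circ+\beta/3-\omega\in[16^\circ,46^\circ]$. Thus $\Lambda_2\ge\frac9{11}-\frac{18}{49}>0$.

Both cases contradict (15).

**Step 5: $H>0$.** On the wall, $\arctan u_{11}-\arctan u_{22}=4\varphi-3\Phi$. So $H=\frac{\sqrt3}2\cos\ell\,\operatorname{Im}(e^{i(4\varphi-3\Phi)}P(0))$, which is positive by Lemma 1.

Off the wall, use the coordinates and orientation $(\tau,\nu)$. For an oriented Euclidean orthonormal tangent frame, $H=\sigma(e_1,e_2)$, where
$$\sigma(U,V)=\operatorname{Im}(\bar U^{\mathsf T}NV),\qquad N=\begin{pmatrix}\cos\ell&i\sin\ell\\-i\sin\ell&-\cos\ell\end{pmatrix}.$$
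Let $Q$ be the complex Hessian of $\log W$. The real Hessian of $\log|W|$ is $BU=\overline{QU}$. The mean curvature of $\Sigma$ is $(\nabla\log|W|)^\perp$. The standard formula for the Laplacian of the Gauss map (compare [W]), with second fundamental form $\mathrm{II}$, then gives
$$L(e_1\wedge e_2)=-|\mathrm{II}|^2e_1\wedge e_2+2\sum_i\mathrm{II}(e_i,e_1)\wedge\mathrm{II}(e_i,e_2)+(Be_1)^\perp\wedge e_2+e_1\wedge(Be_2)^\perp .$$
Apply $\sigma$, and note that $\sigma(ie_1,ie_2)=H$. Up to a smooth multiple of $H$, the function $LH$ equals
$$\sigma(Be_1,e_2)+\sigma(e_1,Be_2)=\operatorname{Im}\big[e^{i\theta}(i\sin\ell\operatorname{tr}Q-2\cos\ell\,Q_{\tau\nu})\big].$$
Here $\operatorname{tr}Q=-9(z_\tau^2+z_\nu^2)^2/W^2$ and $Q_{\tau\nu}=12z_\tau^3z_\nu/W^2$. By (9) and Lemma 1(b), the right side is negative. So $H$ has no interior zero, and Hopf's lemma gives $H_\nu>0$ at any zero on the edge.

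Suppose there is such a zero, say at $r=1$. Put $\zeta=1+ia$. Then $\Phi=\arg\zeta+\arg(\zeta^2+3q^2)$, so $0\le\arg\zeta\le\Phi\le27^\circ$. With $D=1-ac+b^2>0$, the equation says $a+c=-D\tan\Phi$. Hence $c\le0$ and
$$D=\frac{1+a^2+b^2}{1-a\tan\Phi}\le1.72+1.36b^2 .$$
Put $K=\cot\ell>1.9$ and $h=1+\det M+2Ku_{\tau\nu}$, a positive multiple of $H$. At our point $0=h=2-D+2Kb$. Since $b\ge0$, this forces $b>K$.

Along the edge $q$ is nondecreasing, so $\Phi_\tau\le0$. Next, $\partial_\nu z=(ib,1+ic)$ gives
$$\tfrac13|W|\Phi_\nu=\operatorname{Re}\Big(e^{-i\Phi}\big[b(\zeta^2+q^2)-2q\zeta(1+ic)\big]\Big)\ge b\cos\Phi\,(|\zeta|^2+q^2)-2q|\zeta|\ge0 .$$
Thus $\theta_\tau\ge0\ge\theta_\nu$. Let $(g^{ij})=(I+M^2)^{-1}$. Its off-diagonal entry has the sign of $-b(a+c)\ge0$. Since $u_{\tau\tau\tau}=0$ and $h_\tau=0$, we have
$$2g^{\tau\nu}b_\tau+g^{\nu\nu}c_\tau\ge0,\qquad ac_\tau=2(b-K)b_\tau,\qquad g^{\tau\tau}b_\tau+2g^{\tau\nu}c_\tau+g^{\nu\nu}u_{\nu\nu\nu}\le0 .$$
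The first two relations give $b_\tau,c_\tau\ge0$. The third then gives $u_{\nu\nu\nu}\le0$. So
$$h_\nu=cb_\tau+au_{\nu\nu\nu}-2(b-K)c_\tau\le0,$$
which contradicts Hopf's lemma.

**Step 6: the Hessian bound.** Let $\theta_1\ge\theta_2$ be the arctangents of the eigenvalues of $M$. Then $0<H\le\sin(\theta_1-\theta_2+\ell)$, so $\theta_1-\theta_2<152.6^\circ$. Also $|\theta_1+\theta_2|\le27^\circ$. Hence $|\theta_i|<89.8^\circ$, and $\|M\|<300$.

Finally, $-83^\circ\le\psi\le\varphi=(2\beta+E)/5\le63^\circ$. So $|\nabla u|\le9r$, and the three orbit eigenvalues have absolute value at most $18$. ∎

## 5. A family of cones

For $u=r^2f(\vartheta)$, the matrix $M$ in the polar frame is $\left(\begin{smallmatrix}2f&f_\vartheta\\f_\vartheta&2f+f_{\vartheta\vartheta}\end{smallmatrix}\right)$. The orbit eigenvalues are $2f+f_\vartheta\cot(\vartheta+k\pi/3)$ for $k=0,1,2$. If $f(0)=A$, the equation at the wall reads
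$$3\arctan2A+2\arctan(2A+f_{\vartheta\vartheta}(0))=0 .$$
In the unknowns $(f,f_\vartheta/\vartheta)$, equation (1) is an analytic Briot–Bouquet system whose linear part has eigenvalues $0$ and $-2$. So for $|2A|<\sqrt3$ it has a unique even analytic local solution $f_A$, which depends analytically on $A$. Put $u_A=r^2f_A$ and $\varepsilon(A)=f_A(\pi/6)$.

**Proposition 3.** There is $A_*>0$ with the following properties. For $0\le A\le A_*$, the function $u_A$ is a nonnegative smooth solution on $\Omega^*$ satisfying the hypotheses of Proposition 2(i). Moreover $\varepsilon>0$ on $(0,A_*)$, and $\varepsilon(A_*)=0$.

*Proof.* Consider the following open condition on $A$: the solution $f_A$ exists on $[0,\pi/6]$, satisfies $(\star)$, and
$$f_A>0,\qquad\beta<135^\circ,\qquad\operatorname{Re}(z_\tau\bar z_\nu)>0. \tag{16}$$
When $f_A>0$, the equation forces $\partial_\vartheta^2f_A<0$ at every critical point. So $\partial_\vartheta f_A<0$ for $\vartheta>0$, which means $\beta>0$. Thus the condition implies the hypotheses of Proposition 2(i).

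For small $A$ we have $f_A=AY+O(A^2)$, where $Y_{\vartheta\vartheta}+3\cot(3\vartheta)Y_\vartheta+10Y=0$ and $Y(0)=1$. The function $\cos3\vartheta$ solves the same equation with $18$ in place of $10$. By Sturm comparison $Y>0$ on $[0,\pi/6]$, and hence $Y_\vartheta<0$ on $(0,\pi/6]$. Since $\operatorname{Re}(z_\tau\bar z_\nu)=x_\tau x_\nu+u_\tau u_\nu$, the condition holds for small $A>0$.

Let $A_*\le\bar A:=\frac12\tan54^\circ$ be maximal such that the condition holds on $(0,A_*)$. By the uniform Hessian bound, $f_{A_*}$ exists on $[0,\pi/6]$, and Proposition 2(i) applies to it. Along this cone, $T$ increases with $\vartheta$ and (4), (5) hold.

*Claim: $A_*<\bar A$.* Otherwise $\varphi=54^\circ$, $\psi=-81^\circ$ and $\chi=0$ at $T=0$. As long as $\beta\ge90^\circ$, the first term of (5) is nonnegative. The bracket in (5) is bounded, and positive for small $T$. So $\chi\ge0$, and $y=\tan\chi$ satisfies
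$$y'\le(1+y^2)\left(\frac3{9+T^2}-\frac y{2T}\Big[\frac{2-3T}{1+T}+\frac{2T^2}{9+T^2}\Big]\right).$$
The function $\bar y=T(6+5T)/36$ satisfies the reverse inequality on $(0,2]$. Indeed, after clearing denominators that inequality reads
$$(6+5T)^2(108+288T+111T^2-14T^3+5T^4)\le1296(81+46T+15T^2).$$
The left side is convex, so it lies below its chord $3888+138344T$. The right side minus this chord is $101088-78728T+19440T^2$, which has negative discriminant.

The singular term at $T=0$ is decreasing in $y$, so comparison gives $y\le\bar y$. That is, $0\le g\le(6+5T)/72$. This keeps $\beta>117^\circ$ for $T\le2$, while $\beta>90^\circ$ for $T>2$ by (8). So $g\ge0$ throughout, and by (4),
$$\varphi+2\psi\le-108^\circ+\int_0^2\frac{(6+5T)(2-T)}{72(1+T)}\,dT=-108^\circ+\frac{8+3\log3}{72}<-99^\circ .$$
But (6) and (7) give $\varphi+2\psi>-98.9^\circ$ on the edge. This proves the claim.

We now check (16) at $A_*$, supposing that $\varepsilon(A_*)>0$.

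- We have $f_{A_*}>0$, because $f_{A_*}$ is nonincreasing.
- On the wall, $\beta=\frac52\varphi<135^\circ$. Near a first point with $\beta=135^\circ$ we would have $-\omega>T/10$. Then $G\le0$ gives $\chi\ge0$, so $\beta'\le0$ near that point, which is absurd.
- On the edge, $\operatorname{Re}(z_\tau\bar z_\nu)=r^2aq>0$. An interior zero would make the curve $s(\vartheta)$ tangent to the circle $\operatorname{Re}(z_\tau\bar z_\nu)=0$. The link of $\Sigma$ is a horizontal geodesic of $|W|^2g_{S^3}$, so $s(\vartheta)$ is a geodesic of the quotient metric on $\mathbb{CP}^1$. The circle is also a geodesic, being fixed by the isometry $(z_\tau,z_\nu)\mapsto(\bar z_\tau,-\bar z_\nu)$. Tangency would force the curve to lie in the circle, contrary to $s(0)=0$.

So the open condition would hold at $A_*$, contradicting maximality. Hence $\varepsilon(A_*)=0$. ∎

The function $\varepsilon$ is analytic and nonconstant. So it is strictly monotone on some interval $[A-\delta,A]$, for each $A\in(0,A_*]$.

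## 6. Construction of the entire solution

Choose a smooth odd function $h$ with $0<\inf h'\le\sup h'<\infty$ and $h=\arctan$ on $[-400,400]$. In this section a *solution* is an invariant continuous viscosity solution of the uniformly elliptic equation $\sum h(\lambda_i)=0$, equal to a constant multiple of $r^2$ on $\partial\Omega$. We use three regularity facts.

**(R1)** The Dirichlet problem on $\Omega\cap B_R$ is solvable for continuous data. The comparison principle holds, as do Hölder estimates up to the smooth boundary. The difference of two solutions satisfies the Pucci extremal inequalities, and hence the strong maximum principle [CC, CKLS].

**(R2)** Suppose solutions converge locally uniformly to a solution that is smooth on $\Omega^*$. Then on each compact subset of $\Omega^*$ they are eventually smooth and converge smoothly. This follows from Schauder estimates and two theorems. Solutions uniformly close to a smooth solution have interior $C^{2,\alpha}$ estimates [S]. For a $C^1$ operator and smooth boundary data, bounded solutions have $C^{2,\alpha}$ estimates in a fixed neighbourhood of a smooth boundary portion [SS].

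**(R3)** A locally bounded family of smooth solutions on $\Omega^*$ with $\|D^2u\|\le300$ is precompact in $C^\infty_{\rm loc}(\Omega^*)$.

Near the boundary, (R3) follows from [SS]. If third derivatives were unbounded in the interior, point-picking and rescaling at points of $S$ would give a non-quadratic entire solution of (1) with bounded Hessian. Invariance gives $D^2u(x)\,\xi x=\xi\nabla u(x)$ for $\xi\in\mathfrak{so}(3)$. So the two orbit directions that do not degenerate on $S$ become constant eigenvectors of the limit Hessian, with constant eigenvalues. The limit is then a quadratic plus an entire solution in three variables with bounded Hessian. The latter is quadratic by [FC], a contradiction.

**Lemma 4.** A 2-homogeneous solution $r^2f$ with $f(0)=A\in[0,A_*]$ equals $u_A$.

*Proof.* Suppose $f=f_A$ on $[0,\vartheta_0]$, where $0\le\vartheta_0<\pi/6$. On a thin band $|\vartheta-\vartheta_0|<\delta$, the function $r^2(2\delta^2-(\vartheta-\vartheta_0)^2)$ is a positive strict Pucci supersolution. So the maximum principle holds there for 2-homogeneous functions. Hence $f-f_A$ has, weakly, the sign of its value at $\vartheta_0+\delta$ throughout the band. It vanishes at $\vartheta_0$, so it vanishes on the band by the strong maximum principle. ∎

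Let $\mathcal S$ be the set of solutions on $\Omega$ such that $u/r^2$ is nondecreasing along rays, and $0\le u\le u_A$ with equality $u=u_A$ on $\partial\Omega$, for some $A\in[0,A_*]$. By (R1), $\mathcal S$ is compact under locally uniform convergence. It is also invariant under dilation.

By Lemma 4, for $u\in\mathcal S$ the dilates $u^R$ converge to $u_{B(u)}$ as $R\to0$ and to $u_{A(u)}$ as $R\to\infty$. Here $B(u)\le A(u)$ and $\varepsilon(B(u))=\varepsilon(A(u))$. The convergence is smooth by (R2). Since $u\le u_{A(u)}$, the function $A(\cdot)$ is lower semicontinuous. Let $e$ be the unit vector on the wall.

Call $C\in(0,A_*]$ a *crossing value* if there are $C_k<C$ with $C_k\to C$ such that $f_{C_k}\ge f_C$ somewhere in $[0,\pi/6]$.

**Lemma 5.** If $C$ is a crossing value, then some non-homogeneous $u\in\mathcal S$ has $A(u)=C$.

*Proof.* Let $g_k$ equal $f_{C_k}$ up to its first meeting point with $f_C$, and $f_C$ afterwards. The graphs meet transversally, by ODE uniqueness. So $r^2g_k$ is locally a solution or a minimum of two solutions, and is therefore a supersolution.

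Let $u_k$ be the solution on $\Omega\cap B_1$ with boundary values $r^2g_k$. Then $0\le u_k\le r^2g_k\le u_C$. Comparison gives $u_k^R\le u_k$ for $R<1$, so $u_k/r^2$ is nondecreasing along rays. Its limit at $0$ is some $f_{B_k}$ with $B_k\le C_k$ and $\varepsilon(B_k)=\varepsilon(C)$. Hence $B_k<C-\delta$, where $\varepsilon$ is strictly monotone on $[C-\delta,C]$.

Since $u_k\to u_C$ uniformly, there are $R_k\to0$ with $u_k^{R_k}(e)=C-\delta/2$. A subsequence of these dilates converges to some $u\in\mathcal S$. We have $A(u)\in[C-\delta/2,C]$ and $\varepsilon(A(u))=\varepsilon(C)$. So $A(u)=C>u(e)$. ∎

On the gradient graph of $u_A$, let $Y_1>0,Y_2,\dots$ be the Dirichlet eigenfunctions of the link. Harmonic functions on this cone that vanish on its boundary expand in the modes $|z|^{\gamma_i}Y_i$ and $|z|^{-3-\gamma_i}Y_i$, where $0<\gamma_1<\gamma_2\le\cdots$. Since $|Y_i|\le C_iY_1$, each coefficient of a nonnegative such function is dominated, at every radius, by a multiple of the first. So the nonnegative ones are
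$$(c_1|z|^{\gamma_1}+c_2|z|^{-3-\gamma_1})Y_1,\qquad c_1,c_2\ge0. \tag{17}$$
The function $Y_1$ is invariant. In arclength $t$ from the wall it satisfies $\partial_t(|W|\partial_tY_1)=-\lambda|W|Y_1$ with $\lambda>0$. Hence $\partial_\vartheta Y_1/\vartheta<0$ on $[0,\pi/6]$.

**Lemma 6.** Two non-homogeneous elements $u,\tilde u\in\mathcal S$ with $A(u)=A(\tilde u)=A$ are dilates of each other.

*Proof.* By the strong maximum principle, both are less than $u_A$ in $\Omega$. After dilating we may therefore assume $u(e)=\tilde u(e)$.

For large $r$, the differences of $u,\tilde u,u_A$ solve linear elliptic equations. After rescaling, the operators converge smoothly to the Laplacian of the cone.

Let $m(R)=\max_{r=R}(u_A-u)$. By the maximum principle and the interior and boundary Harnack inequalities, the functions $(u_A-u)(Rx)/m(R)$ subconverge as $R\to\infty$. Each limit has the form (17) and is bounded near $0$, so $c_2=0$. Hence $m(2R)/m(R)\to2^{\gamma_1}$. The same holds for $\tilde u$.

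Suppose $u\ne\tilde u$. Fix $\gamma\in(\gamma_1,\gamma_2)$, and put $d(R)=\max_{r=R}|u-\tilde u|$. Then $d$ is nondecreasing, eventually positive, and $o(R^\gamma)$. Choose $R_k$ maximizing $d(R)R^{-\gamma}$ on $[k,\infty)$. The functions $(u-\tilde u)(R_kx)/d(R_k)$ are bounded by $\max(1,r^\gamma)$. So they subconverge, smoothly on compact subsets of $\Omega^*$, to a nonzero multiple of $|z|^{\gamma_1}Y_1$.

Since $Y_1$ has nonzero normal derivative at the boundary, $u-\tilde u$ has one sign on $\Omega\cap\partial B_{R_k}$ for some large $k$. It then has a strict sign in $\Omega\cap B_{R_k}$. This contradicts $u(e)=\tilde u(e)$. ∎

Call $u\in\mathcal S$ *good* if it is smooth on $\Omega^*$, satisfies $(\star)$ and $\|D^2u\|\le300$, and either is homogeneous or has $J/x_2>0$ on $S$. By Propositions 2 and 3, every $u_A$ is good.

**Proposition 7.** Every element of $\mathcal S$ is good.

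*Proof.* Let $A_0$ be the supremum of those $A\in[0,A_*]$ for which every $u\in\mathcal S$ with $A(u)\le A$ is good. The value $A=0$ qualifies.

*Every $u$ with $A(u)=A_0$ is good.* We may assume that $u$ is not homogeneous, so $A_0>0$. Choose $\delta$ so that $\varepsilon$ is strictly monotone on $[A_0-\delta,A_0]$.

There are crossing values $C_k<A_0$ tending to $A_0$. Otherwise $\partial_Cf_C\ge0$ on $[0,\pi/6]$ for all $C$ slightly below $A_0$, and so $f_C\le f_{A_0}$. This inequality is strict, by ODE uniqueness and the strict monotonicity of $\varepsilon$. Comparison on large balls then gives $u\ge u_C$. Letting $C\to A_0$ gives $u=u_{A_0}$, a contradiction.

Lemma 5 provides non-homogeneous $u_k\in\mathcal S$ with $A(u_k)=C_k$. They are good, and $B(u_k)<A_0-\delta$ for large $k$. Dilate them so that $u_k(e)=A_0-\delta/2$. By (R3), a subsequence converges smoothly to some $\tilde u\in\mathcal S$. As in Lemma 5, $A(\tilde u)=A_0$ and $\tilde u$ is not homogeneous. It satisfies the hypotheses of Proposition 2(ii), so it is good. By Lemma 6, $u$ is good.

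*We have $A_0=A_*$.* Otherwise there are $u_k\in\mathcal S$, not good and hence not homogeneous, with $A(u_k)\to A_0$. Any sequence of dilates of the $u_k$ subconverges to an element with $A(\cdot)\le A_0$. That element is good, so the convergence is smooth by (R2).

Any point where smoothness, $(\star)$ or $\|D^2u_k\|<400$ fails can be dilated to the unit sphere. It follows that all three properties hold throughout $\Omega^*$ for large $k$. In particular $u_k$ solves (1). By Proposition 2(ii), $J_k$ must then be negative somewhere in $S$. Dilate such a point to the unit sphere, and pass to a smooth limit $u$.

If $u$ is not homogeneous, then it has $J/x_2>0$, a contradiction. If $u=u_A$, consider the positive harmonic functions $v_k/v_k(e)$, which vanish on $\partial\Omega$. By the Harnack inequalities they subconverge smoothly to a nonzero function $p(|z|)Y_1$ of the form (17). So the forms $dv_k\wedge d|z|^2/v_k(e)$ converge smoothly to
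$$-p(|z|)\,(\partial_\vartheta Y_1)\,(\partial_r|z|^2)\;dr\wedge d\vartheta .$$
Since $\partial_\vartheta Y_1/\vartheta<0$, we get $J_k/x_2>0$ on $S\cap\{r=1\}$ for large $k$. This is again a contradiction. ∎

**Proof of the Theorem.** By Proposition 3, $f_C(\pi/6)>0=f_{A_*}(\pi/6)$ for $0<C<A_*$. So $A_*$ is a crossing value. Lemma 5 gives a non-homogeneous $u\in\mathcal S$ with $A(u)=A_*$. By Proposition 7 it is smooth on $\Omega^*$ with $\|D^2u\|\le300$, so it solves (1). It vanishes on $\partial\Omega$.

Since $B(u)<A_*$ and $\varepsilon(B(u))=0$, we have $B(u)=0$. By (R2), as $x\to0$,
$$u=o(r^2),\qquad\nabla u=o(r),\qquad D^2u\to0 .$$

Extend $u$ to $\mathbb R^5=\overline\Omega\cup(-\overline\Omega)$ by $u(-x)=-u(x)$. On diagonal matrices this is odd reflection across the edge. There $a=0$, so $\Phi=0$, and the equation gives $u_{\nu\nu}=0$. Hence the extension is $C^2$ away from $0$. By the limits above it is also $C^2$ at $0$, with $D^2u(0)=0$.

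The operator in (1) is odd, so the extension solves (1) on all of $\mathbb R^5$. A $C^2$ solution of an analytic elliptic equation is analytic. Finally, as $R\to\infty$, the dilates $u^R$ converge to the odd extension of $u_{A_*}\ne0$, smoothly away from the origin. ∎
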